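\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\par\noindent{\it Proof:}}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pf}{Pfaff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{The decomposition of global conformal invariants\\ with non-polynomial integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alexakis proved that a polynomial in the curvature and its covariant derivatives whose integral is conformally invariant is the sum of a pointwise conformal invariant, a divergence and a multiple of the Pfaffian. We extend this decomposition, in every dimension $n\ge4$, to two classes of integrands that need not be polynomial. The first consists of all continuous functions of $R$ and $\nabla R$ of the critical weight. The second consists of polynomials of any order plus terms with fewer than $n/3$ derivatives whose coefficients are arbitrary continuous functions of $R$. The first class cannot be enlarged to include $\nabla^2R$: we give an explicit counterexample in dimension five that is affine in $\nabla^2R$.
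\end{abstract}

\section{Introduction}
\subsection{Outline of the problem.}

Fix a dimension $n\ge4$, even or odd. A {\it continuous Riemannian scalar} of order $\le k$ is an $O(n)$-invariant continuous function $P(g)$ of the components of $R,\nabla R,\dots,\nabla^kR$ in an orthonormal frame. Continuous Riemannian vector fields are defined in the same way, with equivariance in place of invariance. We say that $P$ has {\it weight} $w$ if $P(t^2g)=t^{-w}P(g)$ for constants $t>0$. (This sign is opposite to that of \cite{A1}.)

We study the scalars of weight $n$ for which
\begin{equation}\label{inv}
\int_MP(e^{2u}g)\,dV_{e^{2u}g}=\int_MP(g)\,dV_g
\end{equation}
for every closed $(M^n,g)$ and every $u\in C^\infty(M)$. The question is whether
\begin{equation}\label{DS}
P(g)=\cW(g)+\dv T(g)+c\cdot\Pf(R),
\end{equation}
where $\cW$ is a {\it conformal invariant}, meaning $\cW(e^{2u}g)=e^{-nu}\cW(g)$. Here $\Pf(R)$ is the Chern--Gauss--Bonnet integrand, taken to be zero for odd $n$.

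For polynomial $P$ this is the conjecture of Deser and Schwimmer \cite{DS}. Alexakis proved it for polynomials of order zero in \cite{A1,A2}, and for all polynomials in \cite{A3}. But (\ref{inv}) has many other solutions. If $W$ is the Weyl tensor, the best known one is $|W|^{n/2}$. Another, for $n\ge7$, is the Yamabe integrand
\[
|\nabla f|^2+\frac{n-2}{4(n-1)}\,\mathrm{Scal}\cdot f^2,\qquad f=|W|^{(n-2)/4},
\]
which has order one and is not pointwise invariant. Both are sums of terms
\begin{equation}\label{term}
F(R)(\nabla^{m_1}R,\dots,\nabla^{m_r}R),\qquad r\ge0,\quad m_i\ge1,
\end{equation}
where $F(R)$ is a multilinear form that depends continuously on $R$. We say that the term (\ref{term}) {\it has $m_1+\dots+m_r$ derivatives}.

\begin{theorem}\label{main}
Let $n\ge4$, and let $P$ be a continuous Riemannian scalar of weight $n$ that satisfies (\ref{inv}). Assume one of the following.
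\begin{enumerate}
\item[(a)] $P$ has order at most one.
\item[(b)] $P$ is the sum of a polynomial scalar of any order and finitely many terms (\ref{term}), each with fewer than $n/3$ derivatives.
\end{enumerate}
Then (\ref{DS}) holds with a continuous conformal invariant $\cW$, a continuous Riemannian vector field $T$ and a constant $c$. The divergence is taken in the weak sense. In case (b), $\cW$ and $T$ are again finite sums of terms (\ref{term}).
\end{theorem}

No differentiability of $P$ is assumed. Our second result shows that the order in (a) is the largest one that works in all dimensions, and that the bound in (b) cannot be dropped.

\begin{theorem}\label{counter}
In dimension five there is a continuous Riemannian scalar $P$ of weight five, a sum of terms (\ref{term}) with at most two derivatives, that satisfies (\ref{inv}) and has no decomposition (\ref{DS}). In fact there is no continuous conformal invariant $\cW$, of any finite order, such that $\int P\,dV=\int\cW\,dV$ for all metrics on the torus.
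\end{theorem}

We do not know whether the bound $n/3$ is optimal for $n\ge6$. We also do not claim that the field $T$ in Theorem \ref{main} is homogeneous under constant rescalings.

\subsection{Relation to earlier work.}

The closest result is the theorem of \cite{A3}, whose hypothesis is the special case of (b) with no non-polynomial terms. The locally conformally flat case had been treated earlier by Branson, Gilkey and Pohjanpelto \cite{BGP}. Boulanger \cite{Bo} and Boulanger, Fran\c cois and Lazzarini \cite{BFL} studied anomalies and global invariants by BRST descent. Versions for submanifolds are considered in \cite{MN,CGKTW}. These works deal with polynomial integrands.

Where $W\neq0$, the metric $|W|g$ depends only on the conformal class. This classical observation suggests taking $\cW(g)=|W|^{n/2}P(|W|g)$. That function is in general unbounded near $W=0$, and our task is to modify $P$ so that the singularity disappears. The modification leaves a polynomial remainder whose integral is conformally invariant only up to terms of high degree in the Weyl tensor and its derivatives. We therefore cannot quote \cite{A3}, and we prove the required stronger form of it (Proposition \ref{second}).

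Several ingredients come from elsewhere. Removing the worst terms one group at a time is the scheme of \cite{A3}. Lemma \ref{null} is in the spirit of Ball, Currie and Olver \cite{BCO}. Lemma \ref{shift} is a form of the covariant Poincar\'e lemma \cite{BDK}. The proof of Lemma \ref{flat} uses a descent, as in \cite{Bo,BFL}, together with the standard contravariant form on a lowest weight module \cite{H}. For the use of such modules in conformal invariant theory, see \cite{BEG}.

\subsection{Outline of the paper.}

Section 2 introduces coordinates on the space of curvature jets, and integrands whose coefficients are distributions in $R$. Section 3 reduces case (a) of Theorem \ref{main} to case (b). Section 4 solves the linearized problem. Section 5 proves case (b) by three successive reductions, and Section 6 proves Theorem \ref{counter}.

\section{Background material.}
\subsection{Coordinates and identities.}\label{coords}

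Choose a point and an orthonormal frame there. In normal coordinates the Taylor series of $g$ is $\exp(h_0+h_1+\cdots)$. Here $h_j$ is a symmetric matrix of homogeneous polynomials of degree $j+2$, subject only to $h_j(x)x=0$. The $h_j$ with $j\le k$ are polynomial coordinates on the space of jets $(R,\dots,\nabla^kR)$, and $h_j$ has weight $j+2$ (see \cite{E}). Let $V_j$ be the space of those $h_j$ with $\tr h_j=0$.

We recall conformal normal coordinates \cite[\S5]{LP}. For each $v\in\R^n$ there is a unique formal series $u=v\cdot x+u_2+u_3+\cdots$ such that $e^{2u}g$ has $\tr h_j=0$ for all $j$. Indeed, $u_j$ does not affect $h_i$ for $i<j-2$, and it changes $\tr h_{j-2}$ by a positive multiple of $(n-2)j(j-1)u_j+|x|^2\Delta u_j$, which is an invertible expression in $u_j$.

Take $v=0$. Let $y_j\in V_j$ be the coefficients of the normalized metric, and put $s_j=-u_{j+2}$. The passage from $h$ to $(y,s)$ is polynomial, preserves weights and has invertible linear part. So $(y,s)$ is again a system of polynomial coordinates, in which $y_j$ and $s_j$ have weight $j+2$. We identify $y_0$ with $W$, and $s_0=-\frac12\mathsf A(x,x)$, where $\mathsf A$ is the Schouten tensor. The jets with $y=0$ are those of conformally flat metrics. By uniqueness of the normalization,
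\begin{equation}\label{action}
y_j(e^{2u}g)=e^{-(j+2)u}\,(v\cdot y(g))_j,\qquad v=du,
\end{equation}
for a polynomial action $y\mapsto v\cdot y$ of the group $\R^n$. This action fixes $0$, and it preserves weights if $v$ is given weight one. Conformal invariants are thus the functions of $y$ of weight $n$ that are invariant under $O(n)$ and under this action.

Let $L_R$ be the linear span of all the coordinates, $L$ the span of the $y$-coordinates, and $L_S=L_R/L$. We write $L_j=V_j^*$. The covariant derivative $\nabla_i$ acts on the coordinates as a polynomial vector field. It raises weight by one and preserves the ideal $(y)$. Let $D_i$ be its linear part. Then $L_R$, $L$ and $L_S$ are modules over $\R[D_1,\dots,D_n]$.

Linearizing at the Euclidean metric $g_0$ describes these modules. The space $L_R$ is the graded dual of the polynomial symmetric $2$-tensors modulo Lie derivatives of $g_0$, with $D_i$ dual to $\partial_i$, and $L$ is the annihilator of the tensors $ug_0$. Let $F,F_0,F_1,F_2$ be the graded duals of the spaces of polynomial functions, vector fields, trace-free symmetric $2$-tensors and symmetric $2$-tensors, respectively. These are free modules, and we have exact sequences
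\begin{equation}\label{res}
\begin{gathered}
0\to L\to F_1\to F_0\to\g^*\to0,\qquad 0\to L_S\to F\to B\to0,\\
0\to L_R\to F_2\to F_0\to\mathfrak e^*\to0.
\end{gathered}
\end{equation}
Here $\g=\mathfrak{so}(n+1,1)$ and $\mathfrak e$ are the spaces of conformal Killing fields and of Killing fields, and $B$ is dual to the affine functions. Thus $B=\R\oplus\R^n$, in weights $0$ and $1$, and
\[
\g^*=\R^n\oplus(\Lambda^2\oplus\R)\oplus\R^n,\qquad\text{in weights }-1,0,1,
\]
where $\Lambda^p=\Lambda^p\R^n$. We denote by $\xi_i$ the standard basis of the weight one part of $B$. In suitable bases $\omega_{ab}$ of $\Lambda^2\subset\g^*$ and $\beta_a$ of the weight one part of $\g^*$,
\begin{equation}\label{Domega}
D_i\omega_{ab}=\delta_{ia}\beta_b-\delta_{ib}\beta_a .
\end{equation}

Conformal Killing fields act on perturbations of the conformal class of $g_0$, so $L$ is a $\g$-module. The translations act by the $D_i$. The special conformal fields act by operators $K_i$ that lower weight by one, and these are the linear parts of the generators of the action (\ref{action}). If $w$ denotes the weight and $M_{lj}$ the infinitesimal rotation $e_k\mapsto\delta_{lk}e_j-\delta_{jk}e_l$, then
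\begin{equation}\label{comm}
[K_l,D_j]=-(\delta_{lj}w+M_{lj}).
\end{equation}
We write $K_v:V_j\to V_{j+1}$ for the transpose of $\sum v_iK_i$. Since $n\ge4$, a perturbation whose linearized Weyl tensor vanishes is trivial. Hence $L$ is generated by $L_0$ under the $D_i$.

\subsection{The operator $I_g(u)$ and null Lagrangians.}

Following \cite{A1}, put $I_g(u)=e^{nu}P(e^{2u}g)-P(g)$. Condition (\ref{inv}) says that $\int I_g(u)\,dV_g=0$. We will vary $g$ as well as $u$ in this identity.

\begin{lemma}\label{null}
Let $N$ be a continuous function of $x$ and of the $m$-jet, $m\ge1$, of a map $f$ with values in an open subset of a vector space. Suppose that $\int N\,dx$ is unchanged by compactly supported variations of $f$. Then $N$ is a polynomial of bounded degree in the $m$th derivatives of $f$, with coefficients continuous in the other variables.
\end{lemma}

\begin{proof}
Replace $f$ by $f+\epsilon^m\chi(x)\theta(\xi\cdot x/\epsilon)a$, where $\theta$ is periodic, $\chi$ is a cutoff and $a$ is a constant vector. Let $\epsilon\to0$, then let $\chi$ tend to the characteristic function of a ball, and shrink the ball. We find that at every jet $p$ the mean over $t$ of $N(p+\theta^{(m)}(t)\,a\otimes\xi^m)$ equals $N(p)$. Since $\theta^{(m)}$ is an arbitrary smooth periodic function of mean zero, $N$ is affine in the direction $a\otimes\xi^m$. These directions span the space of $m$th derivatives, so $N$ is multi-affine in a suitable basis. The coefficients are continuous by interpolation.
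\end{proof}

We will often combine this with the remark that a continuous homogeneous function of negative weight is zero, and one of weight zero is constant.

\subsection{Integrands with distributional coefficients.}

Let $\cB$ be the space of polynomials in the $y_j,s_j$ with $j\ge1$ whose coefficients are tempered distributions in $R=(y_0,s_0)$. Let $\cP\subset\cB$ be the polynomials in all the variables. We call an element {\it regular} if its coefficients are continuous functions of polynomial growth. Scalars and vector fields with components in $\cB$ are always assumed $O(n)$-equivariant. Whenever we solve an equivariant linear equation, we average the solution over $O(n)$.

\begin{definition}
The {\em count} of a monomial is the sum of the indices $j$ of its factors $y_j$ and $s_j$. Let $\cB_q$ consist of the elements of $\cB$ that are polynomials of degree $\le q$ in $s_0,s_1,\dots$, with $\cB_q=0$ for $q<0$. For a term that is polynomial in $s$, put
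\[
\tau=\text{\em count}+2\cdot(\text{\em degree in }s).
\]
Let $\cA_d$ be the span of the terms with $\tau\le d$.
\end{definition}

A term (\ref{term}) with $d$ derivatives has count at most $d$. In $\cA_d$ the Schouten tensor is charged two derivatives, and only $W$ may enter non-polynomially. A monomial in $\cP$ of weight $w$ with $e$ factors $y_j$ has $\tau=w-2e$.

For a scalar $Q$ with smooth coefficients, define $\cE Q$ by
\[
\frac{d}{dt}\Big|_{t=0}\int Q(e^{2tu}g)\,dV_{e^{2tu}g}=\int u\,\cE Q\,dV_g .
\]
Define $\cE'Q$ similarly, using arbitrary variations of $g$. The operators $\cE$, $\cE'$ and $\dv$ act on coefficients as differential operators with polynomial coefficients. They therefore extend to $\cB$, and so do the identities $\cE\dv=0$, $\cE'\dv=0$ and, on $2$-vectors, $\dv\dv=0$.

Every monomial in $\nabla_iy_j$, and in the conformal variation of $y_j$, contains a factor from $y$. Counting weights gives
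\begin{equation}\label{filt}
\nabla_i\cA_d\subset\cA_{d+1},\qquad\cE\cA_d\subset\cA_d .
\end{equation}
In the same way, $\nabla_i$ raises count by at most one, with top part $D_i$. The operators $\cE$ and $\cE'$ raise count by at most two. Their top parts $E$ and $E'$ are the Euler--Lagrange operators of the linearized theory, in which one keeps only the terms free of $y$ and $s$ in the variations of the coordinates, and integrates by parts with the $D_i$.

\begin{lemma}\label{transfer}
Let $Q$ be a regular scalar.
\begin{enumerate}
\item If $Q$ satisfies (\ref{inv}), then $\cE Q=0$. If $\int Q\,dV$ always vanishes, then $\cE'Q=0$.
\item If $Q=\dv S$ in $\cB$, then $\int Q\,dV=0$ on closed manifolds. If $S$ is also regular, then $Q(g)=\dv S(g)$ weakly for every $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed a given metric in a finite-dimensional family $g_p=g+\sum p_\alpha k_\alpha$, where the $k_\alpha$ span the jets of a fixed high order at every point. In a local frame, the map from $(x,p)$ to the curvature jet of $g_p$ at $x$ is a submersion. So elements of $\cB$ pull back, continuously, to distributions in $(x,p)$. The identities that define $\cE$, $\cE'$ and the weak divergence hold after integration against a test function of $p$, because they hold for smooth coefficients. In part 1 this shows that the pullbacks of $\cE Q$ or $\cE'Q$ vanish, and every jet occurs in some family. In part 2 it gives the assertion after integration in $p$, and then at $p=0$ by continuity.
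\end{proof}

\section{The reduction of first order integrands.}

We first record a fact about $L$. A nonzero vector killed by all the $K_i$ is called {\it primary}.

\begin{lemma}\label{primary}
A primary vector of $L$ has weight $2$, $n-2$, $n$ or $n+1$. It never has weight $3$.
\end{lemma}

\begin{proof}
Put $m=n/2$. A primary vector of weight $w$ in an $\mathfrak{so}(n)$-type with highest weight $\lambda$ generates a module with infinitesimal character
\[
(m-w,\ \lambda_1+m-1,\ \lambda_2+m-2,\ \lambda_3+m-3,\ \dots),
\]
defined up to order and signs \cite{H}. Since $V_j\subset\Sym^{j+2}\otimes\Sym^2$, we have $\lambda_i=0$ for $i\ge3$. The module $L$ is generated by $L_0$, for which $w=2$ and $\lambda=(2,\pm2,0,\dots)$. Hence
\[
\{|m-w|,\ \lambda_1+m-1,\ |\lambda_2+m-2|\}=\{m-2,\ m,\ m+1\}.
\]
As $w\ge2$, this gives the first claim. Weight $3$ would require $n=5$ and $\lambda=(2,2)$, and this type does not occur in $\Sym^3\R^5\otimes\Sym^2\R^5$.
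\end{proof}

By duality, the last assertion says that the vectors $K_vy_0$ span $V_1$.

\begin{proposition}\label{orderone}
Let $P$ be as in case (a) of Theorem \ref{main}. Then there is a continuous conformal invariant $G$ such that $P-G$ is as in case (b).
\end{proposition}

\begin{proof}
Let $\Phi(y_0,y_1)$ be the restriction of $P$ to $s=0$. By Lemma \ref{null}, $I_g(u)$ is a polynomial of bounded degree in the third derivatives of $(g,u)$. Taking $u=-s_0-s_1$, we see that $P-\Phi$ is a polynomial in $(y_1,s_1)$. Now take $g$ normalized, and let $u$ be the normalizing series with gradient $v$. We see that
\begin{equation}\label{diff}
\Phi(y_0,y_1+K_vy_0)-\Phi(y_0,y_1)
\end{equation}
is a polynomial in $y_1$, of degree bounded independently of $v$ and $y_0$.

Put $\Phi_0(y_1)=\Phi(0,y_1)$. Replace $(v,y_0)$ by $(v/\epsilon,\epsilon y_0)$ in (\ref{diff}) and let $\epsilon\to0$. It follows that $\Phi_0(y_1+K_vy_0)-\Phi_0(y_1)$ is a polynomial of bounded degree. A continuous function of one variable whose differences of a fixed order all vanish is a polynomial. So $\Phi_0$ is a polynomial of bounded degree along all lines with direction $K_vy_0$. These directions span $V_1$, and therefore $\Phi_0$ is a polynomial.

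Let $\Psi=\Phi-\Phi_0$. Let $y_1^\perp$ be the component of $y_1$ orthogonal to the space $\{K_vy_0:v\in\R^n\}$, and put
\[
G(y_0,y_1)=\Psi(y_0,y_1^\perp).
\]
This is a conformal invariant. For $y_0\neq0$ the map $v\mapsto K_vy_0$ is injective, because it changes $\langle W,\nabla W\rangle$ by $-2|W|^2v$. So $G$ is continuous there. It is also continuous at $y_0=0$, since $\Psi(0,\cdot)=0$ and $|y_1^\perp|\le|y_1|$.

Fix $y_0\ne0$ and write $y_1=y_1^\perp+K_vy_0$. By (\ref{diff}), $\Psi-G$ is a polynomial of bounded degree in $y_1^\perp$. By the argument with differences, it is also one in $v$. Thus $P-G$ is a continuous function that is a polynomial of bounded degree in $\nabla R$. Its coefficients in degree $j$ are continuous functions of $R$ of weight $n-3j$. They vanish for $j>n/3$ and are constant for $j=n/3$.
\end{proof}

\section{The linearized problem.}
\subsection{Koszul homology.}

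For a module $Y$ over $\R[D_1,\dots,D_n]$, let $H_p(Y)$ be the homology of $\Lambda^p\otimes Y$ with differential $\partial=\sum\iota_iD_i$. We give $\Lambda^p$ weight $p$. Thus $H_0(Y)=Y/\sum D_iY$. On tensor products the $D_i$ act by the Leibniz rule. Call $Y$ {\it acyclic} if $H_p(Y)=0$ for all $p\ge1$. The tensor product of any module with a free module is free, hence acyclic. Also $H_0(Y\otimes F)=Y$, by integration by parts.

\begin{lemma}\label{shift}
For every module $Y$ and every $p\ge1$,
\[
H_p(Y\otimes\Sym^eL\otimes\Sym^tL_S)\cong H_{p+2e+t}(Y\otimes\Sym^e\g^*\otimes\Lambda^tB).
\]
The isomorphism respects weights and the action of $O(n)$.
\end{lemma}

\begin{proof}
By (\ref{res}), the complexes $F_1\to F_0\to\g^*$ and $F\to B$, starting in degree zero, resolve $L$ and $L_S$. Take their graded symmetric powers of orders $e$ and $t$, and tensor these with each other and with $Y$. This resolves the module on the left. The last term, in degree $2e+t$, is the module on the right. Every other term is a direct summand of a free module. The claim follows from the long exact sequences.
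\end{proof}

\subsection{The problem modulo polynomials.}

\begin{lemma}\label{modpoly}
Let $a\in\cB$ and $q\ge0$.
\begin{enumerate}
\item If $Ea\in\cB_{q-1}+\cP$, then $a\in\cB_q+\cP+\sum D_i\cB$.
\item If the components of $E'a$ lie in $\cP$, then $a\in\cP+\sum D_i\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hgt Y$ be the largest $p$ with $H_p(Y)\neq0$, and $0$ if $Y$ is acyclic. It is at most $n$. We use two facts.

(i) If $0\to Y\to Y^1\to Y^2\to\cdots$ is exact and $\hgt Y^j\le r$ for all $j$, then $\hgt Y\le r$. This follows from the long exact sequences and the bound $\hgt\le n$.

(ii) Tensoring with $B$, $\g^*$ or $\mathfrak e^*$ does not raise $\hgt$, since these are iterated extensions of trivial modules. By Lemma \ref{shift}, the tensor product of $Y$ with $L$ or $L_S$, and hence with $L_R$, has height at most $\max(\hgt Y-1,0)$.

Put $\bar\cB=\cB/\cP$, and let $\bar\cB_q$ be the image of $\cB_q$. The Poincar\'e lemma holds for polynomials and for tempered distributions, also with parameters. So the exterior derivative in the jet variables gives an exact sequence of modules
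\begin{equation}\label{deRham}
0\to\bar\cB\to\bar\cB\otimes L_R\to\bar\cB\otimes\Lambda^2L_R\to\cdots .
\end{equation}
By (i) and (ii), $\hgt\bar\cB\le\max(\hgt\bar\cB-1,0)$. Hence $\bar\cB$ is acyclic. The same argument in the variables $y$ alone shows that $\bar\cB_0$ is acyclic. Since $\bar\cB_q/\bar\cB_{q-1}=\bar\cB_0\otimes\Sym^qL_S$, every $\bar\cB_q$ is acyclic. So $Y_q=\bar\cB/\bar\cB_q$ has height at most one.

For $q\ge0$, the exterior derivative in the variables $s$ alone gives an exact sequence
\[
0\to Y_q\to Y_{q-1}\otimes L_S\to Y_{q-2}\otimes\Lambda^2L_S\to\cdots .
\]
By (ii), all terms after $Y_q$ are acyclic. By (i), so are $Y_q$ and the cokernel of the first map. Therefore the first arrow in
\[
H_0(Y_q)\to H_0(Y_{q-1}\otimes L_S)\to H_0(Y_{q-1}\otimes F)=Y_{q-1}
\]
is injective. The second is injective because $H_1(Y_{q-1}\otimes B)=0$. The composite is induced by $E$, and this proves part 1.

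Similarly, $E'$ induces $H_0(\bar\cB)\to H_0(\bar\cB\otimes L_R)\to H_0(\bar\cB\otimes F_2)$. The first map is injective by (\ref{deRham}). The second is injective because $H_1(\bar\cB\otimes(F_2/L_R))=H_2(\bar\cB\otimes\mathfrak e^*)=0$.
\end{proof}

\subsection{The problem for polynomials.}\label{polys}

Put $M=\Sym^eL$, and let $M^{(w)}$ be its part of weight $w$. Define
\[
C^{p,q}=\big(\Lambda^p\otimes\Lambda^q\otimes M^{(n-p-q)}\big)^{O(n)}.
\]
Let $\partial$ act on the first exterior factor, and let $\delta=\sum e_l\wedge K_l$ act on the second. On invariant elements, the rotation in (\ref{comm}) can be moved from $M$ to the exterior factors, with a change of sign. The commutator $\partial\delta-\delta\partial$ then becomes $(w-(n-p)+q)\sum_l\iota_l\otimes e_l\wedge$, where $w$ is the weight in $M$. So $\partial$ and $\delta$ commute on $C^{p,q}$.

\begin{lemma}\label{count}
\begin{enumerate}
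\item For $e\ge1$, the differential $\partial$ is exact at $C^{p,q}$ whenever $p\ge1$ and $q\le p+1$.
\item For $t\ge1$, the space of $O(n)$-invariants in $H_1(M\otimes\Sym^{t-1}L_S\otimes B)$ is zero if $e\ge1$. If $e=0$, it has dimension at most one and lies in weight $2t$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{shift}, a class in part 1 is represented by an invariant cycle in $\Lambda^{p+2e}\otimes\Lambda^q\otimes\Sym^e\g^*$. Invariants are combinations of complete contractions \cite{W}. Each of the $p+2e$ skew slots must be paired with a slot of another factor. A factor $\omega_{ab}$ offers two slots, and any other element of $\g^*$ offers at most one. So there is no invariant if $q<p$.

Put $\omega=\sum e_a\wedge e_b\,\omega_{ab}$ and $\beta=\sum e_b\,\beta_b$, and define
\[
\theta_q=\sum_{|I|=q}(e_I\wedge\omega^e)\otimes e_I,\qquad
\theta'_q=\sum_{|I|=q}(e_I\wedge\beta\wedge\omega^{e-1})\otimes e_I .
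\]
By (\ref{Domega}),
\begin{equation}\label{theta}
\partial\theta_q=\pm2e\,(n-q-2e+1)\,\theta'_q,
\end{equation}
and this is nonzero if $q+2e\le n$. If $q=p$, every invariant is a multiple of $\theta_p$, so there is no nonzero invariant cycle.

Let $q=p+1$. By parity, an invariant contains exactly one factor from $\g^*$ of weight $\pm1$, and the other factors are $\omega_{ab}$. Comparing weights gives $n-q=p+2e\pm1$. If $C^{p,q}\neq0$, then $n-p-q\ge2e$, so the sign is $+$. The invariant is then a multiple of $\theta'_q$, which is a boundary by (\ref{theta}).

In part 2, the classes are represented in $\Lambda^{t+2e}\otimes\Sym^e\g^*\otimes\Lambda^{t-1}B\otimes B$. The same count leaves only $\theta_t$, with its last factor $e_I$ placed in the weight one parts of the copies of $B$. It has weight $2t+2e$. The $D_i$ kill those parts, so (\ref{theta}) applies and there is no nonzero invariant cycle when $e\ge1$.
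\end{proof}

Since $L$ is a lowest weight module, it carries an $O(n)$-invariant symmetric bilinear form that extends the inner product of $L_0$ and makes $K_i$ the adjoint of $D_i$ \cite{H}. Different weights are orthogonal. The radical is a submodule, and its vectors of lowest weight are primary. By Lemma \ref{primary}, the form is nondegenerate in weights less than $n-2$. The induced form on $M^{(w)}$ is therefore nondegenerate if $e\ge2$ and $w\le n-1$, and also if $e\ge3$ and $w\le n$. The adjoint of $\delta$ is $\partial$ acting on the second exterior factor. Lemma \ref{count} now gives:
\begin{equation}\label{deltaexact}
\delta\text{ is exact at }C^{q,q}\text{ for }q\ge1,\ e\ge2,\quad\text{and at }C^{0,1}\text{ for }e\ge3 .
\end{equation}

\begin{lemma}\label{flat}
Let $e\ge2$ and $a\in C^{0,0}$. Suppose that $\sum K_ia\otimes\xi_i$ vanishes in $H_0(M\otimes B)$. Then for some $b\in C^{1,0}$ there is a polynomial conformal invariant that equals $a-\partial b$ modulo $(y)^{e+1}$.
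\end{lemma}

\begin{proof}
The sequence $0\to\R^n\to B\to\R\to0$ gives an exact sequence
\[
H_1(M)\to H_0(M)\otimes\R^n\to H_0(M\otimes B).
\]
By Lemma \ref{count}, $H_1(M)$ has no invariants of weight $n$. Hence $\delta a=\partial a_1$ for some $a_1\in C^{1,1}$. Then $\delta a_1$ is a $\partial$-cycle in $C^{1,2}$. Using Lemma \ref{count} repeatedly, we find $a_q\in C^{q,q}$ with $a_0=a$ and $\delta a_q=\partial a_{q+1}$. They vanish for large $q$, for reasons of weight.

Suppose that $q\ge1$ and $\delta a_q=0$. By (\ref{deltaexact}), $a_q=\delta b$. Replacing $a_{q-1}$ by $a_{q-1}-\partial b$ makes it $\delta$-closed and leaves $\partial a_{q-1}$ unchanged. Descending to $q=1$, we obtain $a'=a-\partial b$ with $K_ia'=0$ for all $i$.

Let $\tilde K_i$ be the generators of the full action (\ref{action}). They commute, and $\tilde K_i-K_i$ raises the degree in $y$. Suppose that all $\tilde K_ia'$ lie in $(y)^{e'}$, with $e'>e$. Their parts of degree $e'$ form a $\delta$-closed element of $C^{0,1}$ for the module $\Sym^{e'}L$. By (\ref{deltaexact}), we can remove it by changing $a'$ in degree $e'$. After finitely many steps $\tilde K_ia'=0$, and $a'$ is a conformal invariant.
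\end{proof}

\section{The three reductions.}
\subsection{The first reduction: Bounding the dependence on the Schouten tensor.}

\begin{proposition}\label{first}
Let $Q\in\cB$ be a scalar of count at most $d$ with $\cE Q\in\cP$. Then
\[
Q=a+\pi+\dv S,\qquad a\in\cA_d,\quad\pi\in\cP,
\]
where $S$ has components in $\cB$. If the components of $\cE'Q$ lie in $\cP$, we may take $a=0$.
\end{proposition}

\begin{proof}
Suppose that the decomposition holds up to a remainder $Q'$ of count at most $c\le d$, and let $Q'_c$ be the part of $Q'$ of count $c$. By (\ref{filt}), $\cE Q'\in\cA_d+\cP$. Taking the part of count $c+2$ gives
\[
EQ'_c\in\cB_{q-1}+\cP,\qquad q=\lfloor(d-c)/2\rfloor .
\]
By Lemma \ref{modpoly}, $Q'_c=a_c+\pi_c+\sum D_iS^i$, where $a_c\in\cB_q$ and $\pi_c\in\cP$ have count $c$, and $S$ has count $c-1$. Then $a_c\in\cA_d$, and $Q'-a_c-\pi_c-\dv S$ has count less than $c$. The first claim follows by descending induction on $c$. The second follows in the same way from part 2 of Lemma \ref{modpoly}.
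\end{proof}

\subsection{The second reduction: The polynomial remainder.}

\begin{proposition}\label{second}
Let $\pi$ be a polynomial scalar of weight $n$ with $\cE\pi\in(y)^{e_0}$. Then there are a polynomial conformal invariant $\cW$, a polynomial vector field $T$ and a constant $c$ such that
\[
\pi-\cW-\dv T-c\Pf(R)\in(y)^{e_0}.
\]
\end{proposition}

For $e_0>n/2$ this is the theorem of \cite{A3}.

\begin{proof}
Say that a monomial has type $(e,t)$ if it has degree $e$ in $y$ and degree $t$ in $s$. Order the types lexicographically. The operators $\nabla_i$ do not lower the type. Modulo higher types, they act on the monomials of type $(e,t)$ as the $D_i$ act on $M\otimes\Sym^tL_S$, where $M=\Sym^eL$.

Let $a$ be the part of $\pi$ of lowest type $(e,t)$, and assume $e<e_0$. It suffices to find a combination of a conformal invariant, a divergence and $\Pf(R)$ whose lowest part is $a$. Subtracting it leaves $\cE\pi$ unchanged, and there are only finitely many types of weight $n$.

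Suppose that $t\ge1$. The part of $\cE\pi$ of type $(e,t-1)$ vanishes. It is the image of $a$ under
\[
H_0(M\otimes\Sym^tL_S)\to H_0(M\otimes\Sym^{t-1}L_S\otimes L_S)\to H_0(M\otimes\Sym^{t-1}L_S\otimes F).
\]
The first map is split injective, by Euler's identity. The kernel of the second is $H_1(M\otimes\Sym^{t-1}L_S\otimes B)$. By Lemma \ref{count}, the class of $a$ vanishes unless $(e,t)=(0,n/2)$. In that case it lies in a space of dimension at most one. This space contains the lowest part of $\Pf(R)$, which is a nonzero multiple of $\sigma_{n/2}(\mathsf A)$. After subtracting a multiple of $\Pf(R)$ if necessary, we get $a=\sum D_iT^i$ in $M\otimes\Sym^tL_S$. This is the lowest part of $\dv T$.

Suppose that $t=0$. Then $e\ge2$. Indeed, the only invariant of weight $n$ in $L_R$ is the linearization of $\Delta^{n/2-1}\mathrm{Scal}$, and it does not lie in $L$. The conformal variation of $\pi\,dV$ has a part of type $(e,0)$, which is an element of $M\otimes F$. It equals $\sum K_ia\otimes\xi_i$ plus an element of $M\otimes L_S$ that comes from the part of $\pi$ of type $(e,1)$. Its class in $H_0(M\otimes F)=M$ is the part of $\cE\pi$ of type $(e,0)$, which vanishes. Projecting from $F$ to $B$ gives the hypothesis of Lemma \ref{flat}. So $a$ is the lowest part of a conformal invariant plus a divergence.
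\end{proof}

\subsection{The third reduction: Restoring continuity.}

Proposition \ref{first} produces distributional coefficients. We recover continuous ones from an ellipticity property of the divergence in the curvature variables.

\begin{proposition}\label{third}
Let $N$ be a regular scalar.
\begin{enumerate}
\item If $N=a+\dv S$ with $a\in\cA_d$, then there is such a decomposition with $a$ regular.
\item If $N=\dv S$, then $S$ can be chosen regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\nabla_i=Z_i+Z_i'$, where $Z_i=(\nabla_iW)\cdot\partial/\partial W$. The operator $Z_i'$ has polynomial coefficients and contains no derivative in $W$. Correspondingly, $\dv=Z+Z'$ on multivectors.

Take the Fourier transform in $W$, with dual variable $\zeta\in L_0$. Then $Z_i$ becomes $\sqrt{-1}$ times multiplication by the linear form $\ell_i=D_i\zeta$ in $y_1$. For $\zeta\ne0$ these $n$ forms are independent, because $L$ lies in a free module. Let $b_i(\zeta)\in V_1$ be the dual vectors that are orthogonal to their common kernel, and put $\kappa=\sum e_i\wedge\partial_{b_i}$. On $p$-vectors, the anticommutator of $\kappa$ and $\sum\ell_i\iota_i$ is
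\[
\nu=p+\sum\ell_i\partial_{b_i}.
\]
This operator commutes with both of them. It is diagonalizable, and its eigenvalues are integers $\ge p$. Let $\chi(\zeta)$ be a radial cutoff equal to one near $0$. Let $h$ be the Fourier multiplier $-\sqrt{-1}\,(1-\chi)\kappa\nu^{-1}$, taken to be zero on $\ker\nu$. It is equivariant and has order $-1$. It maps scalars in $\cA_d$ to vectors with components in $\cA_{d-1}$, and
\begin{equation}\label{param}
Zh+hZ=1-\chi\quad\text{on vectors}.
\end{equation}

Let $X_0$ be the span of the $s_0$-derivatives, of all orders $\ge0$, of continuous functions of $(W,s_0)$ of polynomial growth. Put $X_j=(1-\Delta_W)^{j/4}X_0$. A multiplier in $W$ of negative order has an integrable kernel that decays rapidly at infinity, so it preserves $X_0$. Hence the $X_j$ increase, their union is the space of all tempered distributions, and $h$ and $\chi$ map $X_j$ to $X_{j-1}$. Each $X_j$ is preserved by $\partial/\partial s_0$ and by multiplication by polynomials. So $Z'$ preserves the property of having coefficients in $X_j$.

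Suppose that $S$ has coefficients in $X_j$, with $j\ge1$. We have $ZS=N-a-Z'S$, so (\ref{param}) gives
\[
S=\dv(hS)-ha+S_1,\qquad S_1=hN-Z'hS-hZ'S+\chi S .
\]
Therefore $N=(a-\dv ha)+\dv S_1$. The first summand lies in $\cA_d$, and $S_1$ has coefficients in $X_{j-1}$. Repeating this step, we may assume that $S$ has coefficients in $X_0$.

We now define a projection $\cI_d$ of $\cB$ onto $\cA_d$. Consider a term $f(W,s_0)\,\mu$, where $\mu$ is a monomial in the other variables. Project $f(W,\cdot)$ onto the polynomials in $s_0$ of degree at most $(d-\tau(\mu))/2$, orthogonally with respect to an invariant Gaussian measure. This turns coefficients in $X_0$ into regular ones. Also $\cI_dZ=Z\cI_{d-1}$, since $Z$ raises $\tau(\mu)$ by exactly one and does not involve $s_0$. Applying $\cI_d$ to $a=N-ZS-Z'S$, we get
\[
a+\dv\cI_{d-1}S=\cI_dN+Z'\cI_{d-1}S-\cI_dZ'S .
\]
The left side lies in $\cA_d$, and the right side is regular. This proves part 1.

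For part 2, run the first half of the argument with $a=0$ and with the full curvature $R$ in place of $W$. The forms $\ell_i$ are independent because $L_R\subset F_2$. The space $X_0$ now consists of continuous functions of polynomial growth, so the final $S$ is regular.
\end{proof}

\subsection{Conclusion: The proof of Theorem \ref{main}.}

By Proposition \ref{orderone} we may assume case (b). Then $P$ is regular, and it differs from a polynomial by a scalar of count at most $d$, where $3d<n$. By Lemma \ref{transfer}, $\cE P=0$. Proposition \ref{first} gives
\[
P=a+\pi+\dv S,\qquad a\in\cA_d,\quad\pi\in\cP .
\]
The weighted Euler operator preserves $\cA_d$ and the space of divergences. Apply to this equation a polynomial in that operator which equals one at $n$ and vanishes at the other weights occurring in $\pi$. We may thus assume that $\pi$ has weight $n$.

Now $\cE\pi=-\cE a\in\cA_d$. A polynomial of weight $n$ lies in $\cA_d$ exactly when it lies in $(y)^{e_0}$, where $e_0=\lceil(n-d)/2\rceil$. So Proposition \ref{second} gives a polynomial conformal invariant $\cW_0$ and a constant $c$ such that
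\[
P-\cW_0-c\Pf(R)=a+\dv S,\qquad a\in\cA_d,
\]
with new $a$ and $S$. By Proposition \ref{third} we may take $a$ regular. By Lemma \ref{transfer}, $a$ has the same integral as the left side, so it satisfies (\ref{inv}).

Where $W\neq0$, define the conformal invariant
\[
\cW_1(g)=|W|^{n/2}\,a(|W|g).
\]
The conformal factor is $u=\frac12\log|W|$. By (\ref{filt}), $\nabla^iu$ is a sum of terms with $\tau\le i$ whose coefficients are smooth for $W\ne0$. So $y_j(|W|g)$ has $\tau\le j$, and $s_j(|W|g)$ has $\tau\le j+2$. It follows that $\cW_1=\sum f_\mu(W)\,\mu$, where the $\mu$ are monomials in $y_1,y_2,\dots,s_0,s_1,\dots$ with $\tau(\mu)\le d$, and the $f_\mu$ are continuous for $W\neq0$.

The weight of each of these variables is at most three times its value of $\tau$. So $\mu$ has weight at most $3d<n$. Since $\cW_1$ has weight $n$, each $f_\mu$ is homogeneous of positive weight. It therefore extends continuously to $W=0$, and $\cW_1$ is a regular conformal invariant.

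If $W$ vanishes nowhere on a closed $(M,g)$, then $\int\cW_1\,dV=\int a\,dV$ by (\ref{inv}). Such metrics are dense by jet transversality, since $\dim V_0>n$. By continuity the equality holds for all metrics. Thus
\[
N=P-\cW_0-\cW_1-c\Pf(R)
\]
is a regular scalar whose integral always vanishes.

It remains to write $N$ as a divergence. By Lemma \ref{transfer} and the last claim of Proposition \ref{first}, $N=\pi+\dv S$, where $\pi$ is a polynomial scalar whose integral always vanishes. Gilkey \cite{G} proved that a homogeneous polynomial scalar whose integral is independent of the metric is the divergence of a polynomial vector field plus a multiple of $\Pf(R)$. Apply this to the homogeneous parts of $\pi$. The multiple of $\Pf(R)$ is zero, as one sees on the sphere. By Proposition \ref{third}, $N=\dv T$ with $T$ regular. By Lemma \ref{transfer}, this identity holds weakly for every metric. Taking $\cW=\cW_0+\cW_1$ proves Theorem \ref{main}. \hfill$\Box$

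\section{The counterexample with two derivatives.}

In this section $n=5$.

\subsection{The construction.}

Let $\zeta\in L_0$ be the component $W_{1212}$. Put $\eta_1=\eta_2=-1$ and $\eta_3=\eta_4=\eta_5=1$.

\begin{lemma}\label{G}
There is a $\Gamma\in L_2$ such that $K_l\Gamma=\eta_lD_l\zeta$ for each $l$. It satisfies $\sum_lK_l^2\Gamma=-2\zeta$.
\end{lemma}

\begin{proof}
Put $c_l=\eta_lD_l\zeta$. By (\ref{comm}),
\[
K_mc_l-K_lc_m=-(\eta_l+\eta_m)M_{ml}\zeta .
\]
This vanishes, because $\zeta$ is invariant under $O(2)\times O(3)$. So $c\in\Lambda^1\otimes L_1$ is $\delta$-closed.

By Lemma \ref{primary}, $L$ has no primary vector of weight $3$ or $4$, so the form of Section \ref{polys} is nondegenerate on $L_0,L_1,L_2$. To see that $c$ is exact, it is therefore enough to show that $H_1(L)=H_3(\g^*)$ vanishes in weight $4$. This group is a quotient of $\Lambda^3\otimes\mathrm{span}(\beta_a)$. By (\ref{Domega}), a functional on it is given by $3$-forms $U_a$ with $e_a\wedge U_b=e_b\wedge U_a$. Then $(*U_b)_{ac}$ is symmetric in $a,b$ and skew in $a,c$, so it is zero.

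Finally, $\sum K_l^2\Gamma=-2\sum\eta_l\,\zeta=-2\zeta$ by (\ref{comm}).
\end{proof}

Let $f(t)=|t|^{3/2}$. We define $P$ to be the average, over all orthonormal frames, of
\begin{equation}\label{example}
f'(W_{1212})\,\Gamma(y_2)-f(W_{1212})\sum_l\eta_l\mathsf A_{ll}.
\end{equation}
Here $\Gamma(y_2)$ is a linear function of $\nabla^2R$ plus a quadratic function of $R$. So $P$ has weight five, and it is a sum of terms (\ref{term}) with at most two derivatives.

Let $\Theta(W)$ be the average over frames of the tensor $f(W_{1212})\sum\eta_l\,e_l\otimes e_l$. It is a $C^1$ function of $W$. For reasons of weight, the action (\ref{action}) is linear on $(y_0,y_1,y_2)$. The conformal variation of $\mathsf A$ is $-\nabla^2u$. By Lemma \ref{G}, the conformal variation of $P\,dV$ is
\[
\big(\nabla_j\Theta^{lj}\,\nabla_lu+\Theta^{lj}\,\nabla_j\nabla_lu\big)\,dV=\dv(\Theta\nabla u)\,dV .
\]
Hence $P$ satisfies (\ref{inv}).

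\subsection{The proof of Theorem \ref{counter}.}

Suppose that $\cW$ is a continuous conformal invariant of finite order and that $N=P-\cW$ has integral zero for all metrics on the torus. Apply Lemma \ref{null} to $N$ repeatedly, starting from the highest order. We find that $N$ does not depend on the variables of weight greater than five. It is affine in those of weight five, with constant coefficients, and these vanish because $-1\in O(5)$. Finally, $N$ is affine in the variables of weight four. Setting $s=0$ gives
\[
\cW=\cW'(y_0,y_1)+\ell(y_0,y_1)\cdot y_2,
\]
with $\cW'$ and $\ell$ continuous.

Invariance under (\ref{action}) gives
\[
\cW'(y_0,y_1+K_vy_0)=\cW\big(y_0,\ y_1,\ -K_vy_1-\tfrac12K_v^2y_0\big).
\]
Adding the equations for $v$ and $-v$, we obtain
\[
\ell(y_0,y_1)\cdot K_v^2y_0=2\cW'(y_0,y_1)-\cW'(y_0,y_1+K_vy_0)-\cW'(y_0,y_1-K_vy_0).
\]
The function $\cW'$ has weight five, and its arguments have weight at most three. So it is $O(\epsilon^{5/3})$ when $y_0$ and $y_1$ are $O(\epsilon)$. Put $J=\sum_lK_{e_l}^2:V_0\to V_2$. For each constant $\gamma$ we conclude that
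\begin{equation}\label{small}
\cW(y_0,y_1,\gamma Jy_0)=O(\epsilon^{5/3})\quad\text{when }|y_0|+|y_1|=O(\epsilon).
\end{equation}

We test this on random perturbations of a flat torus. Take $\xi\in\R^5$ and a symmetric matrix $a$. The two tensors $a\cos(\xi\cdot x)$ and $a\sin(\xi\cdot x)$ have linearized coordinates $z',z''\in V_0\oplus V_1\oplus V_2$ at the point $x$, and the form $z'\otimes z'+z''\otimes z''$ does not depend on $x$. These forms generate an $O(5)$-invariant convex cone. By averaging, its relative interior contains an invariant element. This element is positive definite, since the jets of plane waves span all jets. It is a finite sum of such forms with rational $\xi$, because a dense convex subset of a convex set contains its relative interior.

Let $k_\alpha$ be the corresponding finitely many tensors. They are defined on a common flat torus. Put $k=\sum p_\alpha k_\alpha$, where the random vector $p$ has a smooth, radial, compactly supported density. Let $z=(z_0,z_1,z_2)$ be the linearized coordinates of $k$ at $x$. The law of $z$ is $O(5)$-invariant and independent of $x$.

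Since $p$ is radial, the conditional expectation of $z_2$ given $(z_0,z_1)$ is linear in $(z_0,z_1)$. It is also equivariant, and it does not involve $z_1$ because $-1\in O(5)$. Now $V_0$ occurs at most once in $V_2$. Indeed, among the contractions of $\partial^4k$ with four free indices, only $\partial^2\Delta k$ has a component of Weyl type; the others are symmetric in three indices. By Lemma \ref{G}, $J\neq0$. Hence
\begin{equation}\label{cond}
\mathbb E[z_2\mid z_0,z_1]=\gamma Jz_0
\end{equation}
for a constant $\gamma$. The linearized Weyl tensor $\dot W$ of $k$ satisfies
\[
\mathbb E\int\langle\Delta\dot W,\dot W\rangle\,dx=-\mathbb E\int|\nabla\dot W|^2\,dx\neq0,
\]
so $\gamma\neq0$.

Let $g_\epsilon=g_0+\epsilon k$. For each $x$, the map $p\mapsto\epsilon^{-1}(y_0,y_1,y_2)(g_\epsilon)(x)$ differs from the linear surjection $p\mapsto z$ by $O(\epsilon)$ in $C^2$. The laws of the two maps therefore differ by $O(\epsilon)$ in total variation, uniformly in $x$. Also $\cW=O(\epsilon^{5/4})$ when $y_0,y_1,y_2$ are $O(\epsilon)$. Since $\cW$ is affine in $y_2$, (\ref{cond}) and (\ref{small}) give
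\[
\mathbb E\,\cW(g_\epsilon)(x)=\mathbb E\,\cW(\epsilon z_0,\epsilon z_1,\epsilon\gamma Jz_0)+O(\epsilon^{9/4})=O(\epsilon^{5/3}).
\]

On the other hand, the second term of (\ref{example}) is $O(\epsilon^{5/2})$. By (\ref{cond}) and Lemma \ref{G},
\begin{align*}
\mathbb E\,P(g_\epsilon)(x)&=\epsilon^{3/2}\gamma\,\mathbb E\big[f'(\zeta(z_0))\,\Gamma(Jz_0)\big]+O(\epsilon^{5/2})\\
&=-3\gamma\,\epsilon^{3/2}\,\mathbb E|\zeta(z_0)|^{3/2}+O(\epsilon^{5/2}).
\end{align*}
The coefficient of $\epsilon^{3/2}$ is nonzero, and $dV_{g_\epsilon}=(1+O(\epsilon))\,dx$. Since $3/2<5/3$, the expectations of $\int P\,dV$ and $\int\cW\,dV$ differ for small $\epsilon$. This contradiction proves Theorem \ref{counter}. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{A1} S. Alexakis, \emph{On the decomposition of global conformal invariants I}, Ann. of Math. (2) {\bf 170} (2009), 1241--1306; arXiv:math/0509571.

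\bibitem{A2} S. Alexakis, \emph{On the decomposition of global conformal invariants II}, Adv. Math. {\bf 206} (2006), 466--502.

\bibitem{A3} S. Alexakis, \emph{The Decomposition of Global Conformal Invariants}, Ann. of Math. Studies {\bf 182}, Princeton University Press, 2012.

\bibitem{BEG} T. N. Bailey, M. G. Eastwood, C. R. Graham, \emph{Invariant theory for conformal and CR geometry}, Ann. of Math. (2) {\bf 139} (1994), 491--552.

\bibitem{BCO} J. M. Ball, J. C. Currie, P. J. Olver, \emph{Null Lagrangians, weak continuity, and variational problems of arbitrary order}, J. Funct. Anal. {\bf 41} (1981), 135--174.

\bibitem{Bo} N. Boulanger, \emph{Algebraic classification of Weyl anomalies in arbitrary dimensions}, Phys. Rev. Lett. {\bf 98} (2007), 261302.

\bibitem{BFL} N. Boulanger, J. Fran\c cois, S. Lazzarini, \emph{A classification of global conformal invariants}, arXiv:1809.05445.

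\bibitem{BDK} F. Brandt, N. Dragon, M. Kreuzer, \emph{The gravitational anomalies}, Nuclear Phys. B {\bf 340} (1990), 187--224.

\bibitem{BGP} T. Branson, P. Gilkey, J. Pohjanpelto, \emph{Invariants of locally conformally flat manifolds}, Trans. Amer. Math. Soc. {\bf 347} (1995), 939--953.

\bibitem{CGKTW} J. S. Case, C. R. Graham, T.-M. Kuo, A. J. Tyrrell, A. Waldron, \emph{A Gauss--Bonnet formula for the renormalized area of minimal submanifolds of Poincar\'e--Einstein manifolds}, arXiv:2403.16710.

\bibitem{DS} S. Deser, A. Schwimmer, \emph{Geometric classification of conformal anomalies in arbitrary dimensions}, Phys. Lett. B {\bf 309} (1993), 279--284.

\bibitem{E} D. B. A. Epstein, \emph{Natural tensors on Riemannian manifolds}, J. Differential Geom. {\bf 10} (1975), 631--645.

\bibitem{G} P. Gilkey, \emph{Local invariants of an embedded Riemannian manifold}, Ann. of Math. (2) {\bf 102} (1975), 187--203.

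\bibitem{H} J. E. Humphreys, \emph{Representations of Semisimple Lie Algebras in the BGG Category $\mathcal O$}, Grad. Stud. Math. {\bf 94}, Amer. Math. Soc., 2008.

\bibitem{LP} J. M. Lee, T. H. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. {\bf 17} (1987), 37--91.

\bibitem{MN} A. Mondino, H. T. Nguyen, \emph{Global conformal invariants of submanifolds}, arXiv:1501.07527.

\bibitem{W} H. Weyl, \emph{The Classical Groups}, Princeton University Press, 1946.

\end{thebibliography}
\end{document}
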